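\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{openproblem}{Open Problem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{problemA}{Problem A}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}

\begin{document}

\title[Square vortex crystallization]{On square vortex crystallization in the Mueller--Ho model without a lattice ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mueller and Ho predicted that a rapidly rotating two-component condensate forms two interlaced square vortex lattices when the coupling ratio $\alpha$ lies between about $0.373$ and $0.926$. Their problem has been studied among states with one vortex of each component per cell. We remove this restriction for an open interval of couplings around $\alpha=1/\sqrt2$. There the square state minimizes the energy among all configurations, periodic or not, and it is the only periodic minimizer up to symmetry. The proof combines a duality for theta functions with an explicit sum rule and uses no computer.
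\end{abstract}

\maketitle

\section{Introduction and main results}

We first describe the model; see \cite{MH,ABN} for its derivation. Identify $\R^2$ with $\C$. Under fast rotation, each component of a Bose--Einstein condensate lies in the lowest Landau level
\[
\LL:=\{\psi(z)=f(z)e^{-\pi|z|^2/2}:\ f\ \text{entire},\ \psi\ \text{bounded}\}.
\]
The zeros of $\psi$ are the vortices. The space $\LL$ is preserved by rotations and by the magnetic translations
\[
T_a\psi(z):=e^{i\pi\Im(z\bar a)}\psi(z-a).
\]
A pair $\Psi=(\psi_1,\psi_2)\in\LL^2$ is \emph{periodic} if $|\psi_1|$ and $|\psi_2|$ have a common lattice of periods $\Gamma$. The shape and the area of its cell are arbitrary. Let $\langle\cdot\rangle$ denote the mean value. We call $\Psi$ \emph{normalized} if $\langle|\psi_1|^2+|\psi_2|^2\rangle=2$. The energy is
\begin{equation}\label{energy}
E_\alpha(\Psi):=\Big\langle \tfrac12|\psi_1|^4+\tfrac12|\psi_2|^4+\alpha|\psi_1|^2|\psi_2|^2\Big\rangle ,
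\end{equation}
where $\alpha$ is the ratio of the inter-component coupling to the intra-component one.

The simplest states come from a lattice $L$ of covolume one, with dual $L^*$. There is a function $\psi_L\in\LL$, unique up to a phase, with simple zeros exactly on $L$ and with
\begin{equation}\label{psiL}
|\psi_L(z)|^2=\sum_{k\in L^*}\epsilon_k\,e^{-\pi|k|^2/2}e^{2\pi i k\cdot z},\qquad \epsilon_k=\pm1,\quad \epsilon_0=1
\end{equation}
(see \cite{MH,ABN}). Hence
\begin{equation}\label{ansatz}
E_\alpha(\psi_L,T_{z_0}\psi_L)=\sum_{k\in L^*}e^{-\pi|k|^2}\big(1+\alpha\cos 2\pi k\cdot z_0\big).
\end{equation}
The choice $L=\Z^2$, $z_0=\frac{1+i}2$ gives the \emph{square state} $\Psi_\square$. In terms of the Jacobi theta functions, its energy is
\[
E^\square_\alpha=\vartheta_3(i)^2+\alpha\vartheta_4(i)^2=\Big(1+\frac{\alpha}{\sqrt2}\Big)\vartheta_3(i)^2,\qquad \vartheta_3(i)^2=1.18034\cdots.
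\]

Mueller and Ho \cite{MH} minimized \eqref{ansatz} numerically over $L$ and $z_0$. As $\alpha$ increases to $1$ they found hexagonal, rhombic, square and rectangular lattices, with the square state for $0.373<\alpha<0.926$. Square vortex lattices were later observed in the laboratory \cite{Sch}. The minimization of \eqref{ansatz} became known as the Mueller--Ho conjecture; it is the subject of the papers \cite{LW1,LW3} of Luo and Wei. It is a finite-dimensional problem, and it leaves the following question open.

\begin{problemA}
Is the square state a true ground state of \eqref{energy}? That is, are there couplings $\alpha$ for which it minimizes $E_\alpha$ among all configurations, with any number of vortices per cell or with no periods at all?
\end{problemA}

For one component, the corresponding question is Abrikosov's problem. Its lattice version follows from Montgomery's theorem \cite{Mon}. The unrestricted version was recently solved by Di Fratta and Slastikov \cite{DS} and in \cite{AR}, by means of the following result. Let $\Lambda$ be the hexagonal lattice of covolume one, put $\theta_\triangle(y):=\sum_{k\in\Lambda}e^{-\pi y|k|^2}$, and write $\widehat\varphi(\xi)=\int\varphi(k)e^{-2\pi ik\cdot\xi}dk$.

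\begin{thmA}[{\cite[Theorem 1.2]{OA}}]
For each $y>0$ there is a real radial Schwartz function $f_y$ on $\R^2$ with $f_y(k)\le e^{-\pi y|k|^2}$ and $\widehat f_y\ge0$. Equality holds in the first inequality on $\Lambda\setminus\{0\}$, and in the second on $\Lambda^*\setminus\{0\}$.
\end{thmA}

These functions are adapted to the hexagonal lattice and give no sharp bound for a square one. Our main result answers Problem A affirmatively, and its proof does not use Theorem A.

\begin{theorem}[Square crystallization]\label{Th1}
There exist $\alpha_-<\frac1{\sqrt2}<\alpha_+$ such that, for every $\alpha\in[\alpha_-,\alpha_+]$ and every normalized periodic pair $\Psi$,
\[
E_\alpha(\Psi)\ \ge\ \Big(1+\frac{\alpha}{\sqrt2}\Big)\vartheta_3(i)^2 .
\]
Equality holds if and only if $\Psi=\Psi_\square$ up to a rotation, a magnetic translation and a constant phase in each component.
\end{theorem}

The two components are not assumed to have equal mass. Periodicity can also be dropped from the lower bound.

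\begin{corollary}[Arbitrary configurations]\label{Co1}
Let $\alpha\in[\alpha_-,\alpha_+]$ and $B_R:=[-\frac R2,\frac R2)^2$. If $\psi_1,\psi_2\in\LL$ and $R^{-2}\int_{B_R}(|\psi_1|^2+|\psi_2|^2)\to2$, then
\[
\liminf_{R\to\infty}\frac1{R^2}\int_{B_R}\Big(\tfrac12|\psi_1|^4+\tfrac12|\psi_2|^4+\alpha|\psi_1|^2|\psi_2|^2\Big)\ \ge\ E_\alpha^\square .
\]
\end{corollary}

Together with Theorem A, this shows that three of the predicted shapes occur without any ansatz.

\begin{corollary}[Hexagonal, square and rectangular ground states]\label{Co2}
The minimum of $E_\alpha$ over normalized periodic pairs is given by the following table.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Coupling & $-1<\alpha\le0$ & $\alpha_-\le\alpha\le\alpha_+$ & $\alpha=1$\\
\hline
Minimum & $(1+\alpha)\theta_\triangle(1)$ & $E^\square_\alpha$ & $2\theta_\triangle(2)$\\
\hline
Attained by & hexagonal & square & rectangular, ratio $\sqrt3$\\
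\hline
\end{tabular}
\end{center}
\end{corollary}

\begin{remark}
The first and third columns depend on the preprint \cite{OA}, and the first is essentially the one-component theorem of \cite{DS,AR}. The new content is the middle column. To our knowledge, no square vortex lattice was previously known to be a ground state among all configurations.
\end{remark}

Our strategy has parallels in the work of Luo and Wei \cite{LW2} on hexagonal to square transitions among lattices. They use the duality $y\leftrightarrow1/y$ in the Gaussian parameter, reduce the problem to the boundary of a fundamental domain, and decide signs there through quotients of theta functions. A general configuration has no shape parameter, but the duality survives. We therefore let the Gaussian parameter itself range over a fundamental domain. We attach three theta functions to $\Psi$, divide them by those of $\Psi_\square$, and express the excess energy through boundary values of the quotients.

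Several ingredients are borrowed. The duality in Section 3 is a form of Moyal's identity \cite{Fol}, and Gaussian sums with nonnegative weights are also the starting point of \cite{DS,AR}. Similar systems of three theta functions appear in the modular bootstrap \cite{LS}. Contour integrals that produce squared sines are due to Viazovska \cite{Via}, logarithmic kernels appear in \cite{CKMRV}, and the formulation on a cut plane follows \cite{HMR}. The freedom left by integers that are not norms of lattice vectors is exploited in \cite{Sar,OA}.

We have not computed $\alpha_\pm$, and we do not reach the whole range predicted in \cite{MH}.

\begin{openproblem}
Show that $\Psi_\square$ minimizes $E_\alpha$ among all configurations whenever it minimizes \eqref{ansatz}.
\end{openproblem}

Section 2 collects facts on theta functions and on $\LL$. Section 3 establishes the duality, and Section 4 proves the sum rule. Sections 5 and 6 show that its weights are positive at and near $\alpha=1/\sqrt2$. Section 7 treats the case of equality and completes the proofs.

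\section{Preliminaries}

For $\Im\tau>0$ put $q=e^{i\pi\tau}$ and
\[
\vartheta_2=\sum_{n\in\Z}e^{i\pi\tau(n+\frac12)^2},\qquad \vartheta_3=\sum_{n\in\Z}q^{n^2},\qquad \vartheta_4=\sum_{n\in\Z}(-1)^nq^{n^2},\qquad \lambda=\frac{\vartheta_2^4}{\vartheta_3^4}.
\]
We use the following classical facts. The three theta functions have no zeros, $1-\lambda=\vartheta_4^4/\vartheta_3^4$, and
\begin{equation}\label{theta}
\begin{aligned}
(\vartheta_3^2,\vartheta_4^2,\vartheta_2^2)(-1/\tau)&=-i\tau\,(\vartheta_3^2,\vartheta_2^2,\vartheta_4^2)(\tau),\\
(\vartheta_3^2,\vartheta_4^2,\vartheta_2^2)(\tau\pm1)&=(\vartheta_4^2,\vartheta_3^2,\pm i\vartheta_2^2)(\tau).
\end{aligned}
\end{equation}
So $\lambda(-1/\tau)=1-\lambda(\tau)$, $\lambda(i)=\frac12$ and $\lambda(\tau\pm1)=\lambda(\tau)^*$, where
\[
x^*:=\frac{x}{x-1}.
\]
The function $\lambda$ maps the fundamental domain
\[
\mathcal D:=\{\tau:\ \Im\tau>0,\ |\Re\tau|<1,\ |\tau\pm\tfrac12|>\tfrac12\}
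\]
conformally onto the cut plane $\mathcal U:=\C\setminus\big((-\infty,0]\cup[1,\infty)\big)$. The imaginary axis goes to $(0,1)$, and the right half of $\mathcal D$ goes to the upper half-plane. All logarithms below are principal.

\begin{lemma}\label{Lzero}
Let $0\ne\psi\in\LL$ have $\Gamma$-periodic modulus. Then $T_\gamma\psi$ is a unimodular multiple of $\psi$ for each $\gamma\in\Gamma$. The number of zeros of $\psi$ in a cell, with multiplicity, equals the area of the cell.
\end{lemma}

\begin{proof}
The quotient $T_\gamma\psi/\psi$ is meromorphic with modulus one, hence constant. For the second claim, integrate $\Delta\log|\psi|=2\pi\sum_{\psi(p)=0}\delta_p-2\pi$ over $\C/\Gamma$.
\end{proof}

Let $\Psi$ be a periodic pair, with $\psi_j=f_je^{-\pi|z|^2/2}$. Define the entire functions
\[
H_{jl}(z,\zeta):=f_j(z)\overline{f_l(\bar\zeta)}\,e^{-\pi z\zeta},\qquad\text{so that}\qquad H_{jl}(z,\bar z)=\psi_j(z)\overline{\psi_l(z)}.
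\]

\begin{lemma}\label{LW}
There are bounded functions $W_{jl}$, each supported on a coset of $\Gamma^*$, such that
\[
H_{jl}\Big(z+\frac y2,\bar z-\frac{\bar y}2\Big)=\sum_kW_{jl}(k)\,e^{-\pi|k|^2/2}\,e^{-\pi\Im(\bar ky)}\,e^{2\pi ik\cdot z}\qquad(z,y\in\C).
\]
Moreover $W_{lj}(-k)=\overline{W_{jl}(k)}$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lzero} and analytic continuation, the shift $(z,\zeta)\mapsto(z+\gamma,\zeta+\bar\gamma)$ multiplies $H_{jl}$ by a unitary character of $\Gamma$. Being entire, $H_{jl}$ has an everywhere convergent Fourier expansion $\sum_kc(k)e^{i\pi(\bar kz+k\zeta)}$ over a coset of $\Gamma^*$. This is the stated formula with $W_{jl}(k)=c(k)e^{\pi|k|^2/2}$.

Since $\psi_j$ and $\psi_l$ are bounded, the left side is $O(e^{\pi|y|^2/2})$ uniformly in $z$. Taking $y=-ik$ gives $|c(k)|e^{\pi|k|^2}\le Ce^{\pi|k|^2/2}$. The last claim follows by conjugation at $y=0$.
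\end{proof}

\section{The duality}

The goal of this section is to attach to $\Psi$ a holomorphic map $F:\mathcal U\to\C^3$ whose value at $\frac12$ gives the excess energy. Everything rests on the following identity. For $k\in\R^2$, define the tempered measures
\[
\mu^k_{jl,mn}:=\sum_\xi W_{jl}\Big(\frac k2+\xi\Big)W_{mn}\Big(\frac k2-\xi\Big)\,\delta_\xi .
\]

\begin{proposition}[Exchange identity]\label{Pex}
For every Schwartz function $\varphi$,
\[
\int\varphi(\xi)\,d\mu^k_{jl,mn}(\xi)=\int\widehat\varphi(-i\xi)\,d\mu^k_{jn,ml}(\xi).
\]
\end{proposition}

\begin{proof}
The definition of $H_{jl}$ gives
\[
H_{jl}(z_1,\bar z_1)H_{mn}(z_2,\bar z_2)=e^{-\pi|z_1-z_2|^2}H_{jn}(z_1,\bar z_2)H_{ml}(z_2,\bar z_1).
\]
Put $z_1=z+\frac y2$ and $z_2=z-\frac y2$, insert Lemma \ref{LW}, and compare the coefficients of $e^{2\pi ik\cdot z}$. After cancelling $e^{-\pi|k|^2/4}$ we obtain
\[
\int e^{-\pi|\xi|^2}e^{2\pi i\xi\cdot y}\,d\mu^k_{jl,mn}=\int e^{-\pi|y+i\xi|^2}\,d\mu^k_{jn,ml}.
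\]
This is the claim for $\varphi=e^{-\pi|\xi|^2}e^{2\pi i\xi\cdot y}$. These functions span a dense subspace of the Schwartz space. Indeed, if a tempered distribution annihilates them all, its product with $e^{-\pi|\xi|^2}$ has zero Fourier transform.
\end{proof}

From now on $\Psi$ is normalized. Introduce the nonnegative weights
\[
P:=\tfrac14|W_{11}+W_{22}|^2,\qquad M:=\tfrac14|W_{11}-W_{22}|^2,\qquad Q:=|W_{12}|^2,
\]
and the theta functions
\[
(\Theta_1,\Theta_2,\Theta_3)(\tau):=\sum_k\big(P+M,\ P-M,\ Q\big)(k)\,e^{i\pi\tau|k|^2}.
\]
The normalization says that $P(0)=1$. Parseval's identity gives
\begin{equation}\label{Pars}
E_\alpha(\Psi)=\Theta_1(i)+\alpha\Theta_2(i).
\end{equation}
Note that $P+M=\frac12(|W_{11}|^2+|W_{22}|^2)$ and $P-M=\Re(W_{11}\overline{W_{22}})$. So Proposition \ref{Pex} with $k=0$ gives, for radial $\varphi$,
\begin{equation}\label{dual}
\sum(P+M)\varphi=\sum(P+M)\widehat\varphi,\qquad \sum(P-M)\varphi=\sum Q\,\widehat\varphi .
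\end{equation}
Taking Gaussians for $\varphi$, we find
\begin{equation}\label{dualT}
(\Theta_1,\Theta_2,\Theta_3)(-1/\tau)=-i\tau\,(\Theta_1,\Theta_3,\Theta_2)(\tau).
\end{equation}
This is the first law in \eqref{theta}. The second law fails for a general $\Psi$, and we shall measure the excess energy by this failure.

Define $F=(F_1,F_2,F_3)$ on $\mathcal U$ by
\[
F(\lambda(\tau)):=\Big(\frac{\Theta_1}{\vartheta_3^2}-1,\ \frac{\Theta_2}{\vartheta_4^2}-1,\ \frac{\Theta_3}{\vartheta_2^2}-1\Big)(\tau),\qquad\tau\in\mathcal D .
\]
Let $F^\pm$ be its boundary values on the upper and lower sides of the cuts. By \eqref{Pars},
\begin{equation}\label{excess}
E_\alpha(\Psi)-E^\square_\alpha=\vartheta_3(i)^2\Big(F_1(\tfrac12)+\frac{\alpha}{\sqrt2}F_2(\tfrac12)\Big).
\end{equation}
For vectors in $\C^3$ write $\sS(v_1,v_2,v_3)=(v_1,v_3,v_2)$ and $\sT(v_1,v_2,v_3)=(v_2,v_1,v_3)$. The dot product on $\C^3$ is bilinear.

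\begin{lemma}\label{LF}
We have $F(1-x)=\sS F(x)$. As $x\to\infty$, $F=O(|x|^{1/2})$. As $x\to0$, for some $\delta\in(0,\frac12]$,
\[
F_1=O(1),\qquad F_1+F_2=O(|x|^\delta),\qquad F_3=O(|x|^{-1/2}).
\]
\end{lemma}

\begin{proof}
The symmetry follows from \eqref{theta} and \eqref{dualT}. As $x\to0$ we have $|x|\asymp|q|$, and the $\Theta_j$ are bounded. Also $\Theta_1+\Theta_2=2+O(|q|^\delta)$, because $P(0)=1$ and $P$ has discrete support. This gives the estimates at $0$.

At infinity it suffices, by symmetry, to treat $\Im x\ge0$. Then $\tau=1-1/\sigma$, where $0\le\Re\sigma\le1$ and $|x|\asymp e^{\pi\Im\sigma}$. By \eqref{theta}, each $|\vartheta_j(\tau)|^2$ is at least a constant times $|\sigma||x|^{-1/2}$. The weights are bounded, so $\Theta_j(\tau)=O(1/\Im\tau)=O(|\sigma|)$.
\end{proof}

For $0<x<1$ put
\[
\mathrm DF(x):=2F(x)-\sT F^+(x^*)-\sT F^-(x^*).
\]
With $x=\lambda(it)$, define the nonnegative functions
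\[
\begin{gathered}
\mathcal P(x):=\sum_kP(k)\sin^2\frac{\pi|k|^2}2\,e^{-\pi t|k|^2},\qquad
\mathcal M(x):=\sum_kM(k)\cos^2\frac{\pi|k|^2}2\,e^{-\pi t|k|^2},\\
\mathcal Q(x):=\sum_kQ(k)\sin^2\frac{\pi(|k|^2-\frac12)}2\,e^{-\pi t|k|^2}.
\end{gathered}
\]

\begin{lemma}\label{LD}
For $\eta\in\C^3$ and $x=\lambda(it)$,
\[
\eta\cdot\mathrm DF(x)=\frac4{\vartheta_3(it)^2}\Big(K^+[\eta]\,\mathcal P+K^-[\eta]\,\mathcal M+K^0[\eta]\,\mathcal Q\Big),
\]
where
\[
K^\pm[\eta]:=\eta_1\pm\frac{\eta_2}{\sqrt{1-x}},\qquad K^0[\eta]:=\frac{\eta_3}{\sqrt x}.
\]
\end{lemma}

\begin{proof}
The values $F^\pm(x^*)$ correspond to $\tau=it\pm1$. By \eqref{theta}, the components of $\mathrm DF$ are
\[
\begin{aligned}
\vartheta_3^{-2}\big(2\Theta_1(it)-\Theta_2(it+1)-\Theta_2(it-1)\big)&=4\vartheta_3^{-2}(\mathcal P+\mathcal M),\\
\vartheta_4^{-2}\big(2\Theta_2(it)-\Theta_1(it+1)-\Theta_1(it-1)\big)&=4\vartheta_4^{-2}(\mathcal P-\mathcal M),\\
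\vartheta_2^{-2}\big(2\Theta_3(it)+i\Theta_3(it+1)-i\Theta_3(it-1)\big)&=4\vartheta_2^{-2}\mathcal Q,
\end{aligned}
\]
with each $\vartheta_j$ evaluated at $it$. Now use $\vartheta_4^2=\sqrt{1-x}\,\vartheta_3^2$ and $\vartheta_2^2=\sqrt x\,\vartheta_3^2$.
\end{proof}

\section{A sum rule on the boundary}

In this section we recover $F$ from $\mathrm DF$. Fix $w\in\mathcal U$ and $v\in\C^3$. Put $\ell_1=\log w$ and $\ell_2=\log(1-w)$, and consider the following data.
\[
\begin{array}{c|c|c|c}
j&p_j&v^{(j)}&L_j\\ \hline
1&w&(v_1,v_2,v_3)&\ell_1\\
2&1-w&(v_1,v_3,v_2)&\ell_2\\
3&w/(w-1)&(v_2,v_1,v_3)&\ell_1-\ell_2\\
4&1/(1-w)&(v_2,v_3,v_1)&-\ell_2\\
5&1/w&(v_3,v_2,v_1)&-\ell_1\\
6&(w-1)/w&(v_3,v_1,v_2)&\ell_2-\ell_1
\end{array}
\]
Let $r=v_1+v_2+v_3$ and $c=v_1(\ell_1+\ell_2)+v_2(\ell_1-2\ell_2)+v_3(\ell_2-2\ell_1)$. Define
\begin{equation}\label{kernel}
\eta^{v,w}(x):=\sum_{j=1}^6v^{(j)}\,\frac{\log x-L_j}{x-p_j}+(1,1,0)\,\frac{c-r\log x}{x}-(1,0,1)\,\frac{r\log x}{x-1}.
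\end{equation}
The terms with $j=1,2$ and the last term have removable singularities. The points $p_3,\dots,p_6$ lie outside $[0,1]$. Hence $\eta^{v,w}$ is holomorphic in $x$ near $(0,1]$, and it is holomorphic in $w$.

\begin{proposition}[Sum rule]\label{Psum}
For all $w\in\mathcal U$ and $v\in\C^3$,
\[
v\cdot F(w)=\frac1{2\pi^2}\int_0^1\eta^{v,w}(x)\cdot\mathrm DF(x)\,dx .
\]
\end{proposition}

The proof needs two lemmas. Write $\eta=\eta^{v,w}=u\log x+g$, where $u$ and $g$ are triples of rational functions. For any triple $f$, set
\[
(f|S)(x):=-\sS f(1-x),\qquad (f|T)(x):=-(x-1)^{-2}\,\sT f(x^*).
\]
Up to the permutation of components, these are the pull-backs of $f\,dx$ by $x\mapsto1-x$ and $x\mapsto x^*$.

\begin{lemma}\label{Lfe}
We have $u|S=u|T=u$ and $g|T=g-g|S$.
\end{lemma}

\begin{proof}
By continuity we may assume that the $p_j$ are distinct. The table gives $\sum_jv^{(j)}=2r(1,1,1)$ and $\sum_jL_jv^{(j)}=c(1,0,-1)$. So $u\,dx$ and $g\,dx$ have only simple poles on the Riemann sphere, with these residues:
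\[
\begin{array}{c|cccc}
&p_j&0&1&\infty\\ \hline
u\,dx&v^{(j)}&-r(1,1,0)&-r(1,0,1)&-r(0,1,1)\\
g\,dx&-L_jv^{(j)}&c(1,1,0)&0&-c(0,1,1)
\end{array}
\]
Such differentials are determined by their residues. The residue of $f|S$ at $p$ is $\sS$ applied to the residue of $f$ at $1-p$. The same holds for $f|T$, with $\sT$ and $p^*$.

The map $x\mapsto1-x$ exchanges $0$ and $1$, fixes $\infty$, and permutes the indices $j$ by $S=(12)(34)(56)$. The map $x\mapsto x^*$ exchanges $1$ and $\infty$, fixes $0$, and permutes the indices by $T=(13)(26)(45)$. The first table shows that
\[
v^{(Sj)}=\sS v^{(j)},\qquad v^{(Tj)}=\sT v^{(j)},\qquad L_{Tj}=L_j-L_{Sj}.
\]
This proves the three identities at the points $p_j$. At $0$, $1$ and $\infty$ they are read off from the second table.
\end{proof}

\begin{lemma}\label{Lend}
We have
\begin{equation}\label{defect}
\eta_2(1)=2\big(w\log w+(1-w)\log(1-w)\big)\Big(v_1-\frac{v_2}{1-w}-\frac{v_3}{w}\Big).
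\end{equation}
As $x\to0$, locally uniformly in $w$,
\[
\eta_1=O\Big(\Big|\frac{\log x}{x}\Big|\Big),\qquad \eta_1-\eta_2=O(|\log x|),\qquad \eta_3=-\tfrac12\eta_2(1)+O(|x\log x|).
\]
\end{lemma}

\begin{proof}
For $j=1,\dots,6$, the numbers $1/(1-p_j)$ are
\[
\frac1{1-w},\quad \frac1w,\quad 1-w,\quad -\frac{1-w}w,\quad -\frac w{1-w},\quad w .
\]
Inserting them in $\eta_2(1)=c-\sum_jv_2^{(j)}L_j/(1-p_j)$ gives \eqref{defect}. The first two estimates are visible in \eqref{kernel}.

The functions $u_3,g_3$ are regular at $0$, and $u_2,g_2$ are regular at $1$. Evaluate the third components of $u|T=u$ and $g|T=g-g|S$ at $x=0$. This gives $u_3(0)=0$ and $-g_3(0)=g_3(0)+g_2(1)$. Since $g_2(1)=\eta_2(1)$, the last estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Psum}]
By Lemmas \ref{LF} and \ref{Lend}, the functions $\eta\cdot F$ and $\eta\cdot\sT F^\pm(x^*)$ are $O(x^{\delta-1}|\log x|)$ near $0$ and $O((1-x)^{-1/2})$ near $1$. These bounds are locally uniform in $w$. So both sides of the sum rule are continuous in $w$, and we may assume that $w\notin\R$ and that the $p_j$ are distinct. The substitution $x\mapsto x^*$ gives
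\begin{equation}\label{split}
\int_0^1\eta\cdot\mathrm DF=2\int_0^1\eta\cdot F+\int_{-\infty}^0(\eta|T)\cdot(F^++F^-).
\end{equation}

Let $\Omega^\pm$ be the restriction of $\eta|T$ to the half-plane $\pm\Im x>0$, extended to its boundary. In that half-plane, $\log x^*=\log x-\log(1-x)\mp i\pi$. Hence Lemma \ref{Lfe} gives
\begin{equation}\label{Om}
\Omega^\pm=\eta-\eta|S\mp i\pi u,\qquad \Omega^+|S=-\Omega^- .
\end{equation}

We locate the poles of $\Omega^+$ in the upper half-plane. Since $\eta$ is regular at $p_1$ and $p_2$, the function $\eta|T$ is regular at $p_3$ and $p_6$. By the second identity in \eqref{Om}, it is regular at $p_4$ and $p_5$ too. Exactly one of $p_1,p_2$ lies in the upper half-plane, and both $\eta$ and $\eta|S$ are regular there. Also $v^{(2)}\cdot F(1-w)=v\cdot F(w)$. So in either case the only possible pole of $\Omega^+\cdot F$ has residue $-i\pi\,v\cdot F(w)$.

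Near $0$ we have $\Omega^\pm\cdot F=O(|x|^{\delta-1}|\log x|)$, because $u$ and $\eta|S$ have the same kind of bounds as $\eta$: the first two components are $O(|x^{-1}\log x|)$, while their difference and the third component are $O(|\log x|)$. The point $1$ is symmetric to $0$ by \eqref{Om}. At infinity $\eta|T=O(|x|^{-2})$, so $\Omega^+\cdot F=O(|x|^{-3/2})$. The residue theorem therefore gives
\begin{equation}\label{res}
\int_\R\Omega^+\cdot F^+=2\pi^2\,v\cdot F(w).
\end{equation}

Split the line at $0$ and $1$. The part over $(-\infty,0)$ is $\int_{-\infty}^0(\eta|T)\cdot F^+$. By the substitution $x\mapsto1-x$ and \eqref{Om}, the part over $(1,\infty)$ is $\int_{-\infty}^0(\eta|T)\cdot F^-$. The same substitution gives
\[
\int_0^1(\eta|S)\cdot F=-\int_0^1\eta\cdot F,\qquad \int_0^1u\cdot F=0 .
\]
So the part over $(0,1)$ is $2\int_0^1\eta\cdot F$. Thus the left side of \eqref{res} equals the right side of \eqref{split}.
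\end{proof}

\section{The analysis at $\alpha=1/\sqrt2$}

By \eqref{excess}, this coupling corresponds to $w=\frac12$ and $v=(1,\frac12,0)$. Let $\eta^0$ be the associated kernel. Its three components turn out to have a common positive factor.

\begin{proposition}\label{Ppos}
We have $\eta^0(x)=x^{-1}\Phi(x)\big(1,(1-x)^2,x^2\big)$, where
\[
\Phi(x):=3\,\frac{(1-x+x^2)\log x+(1-x^2)\log2}{(1-x^2)(2x-1)(2-x)}.
\]
There is $c_0>0$ such that $\Phi(x)\ge c_0(1+|\log x|)$ on $(0,1)$.
\end{proposition}

\begin{proof}
Here $r=\frac32$ and $c=-\frac32\log2$, so \eqref{kernel} reads
\[
\begin{aligned}
2\eta^0={}&(4,1,1)\frac{\log2x}{x-\frac12}+(1,4,1)\frac{\log x}{x+1}+(1,1,4)\frac{\log(x/2)}{x-2}\\
&-3(1,1,0)\frac{\log2x}{x}-3(1,0,1)\frac{\log x}{x-1}.
\end{aligned}
\]
Collecting the coefficients of $\log x$ and $\log2$ gives
\[
\eta^0_3=x\Phi,\qquad \eta_2^0=\frac{(1-x)^2}x\,\Phi,\qquad \eta_1^0-\eta_2^0=(2-x)\Phi .
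\]
This is the stated formula.

To find the sign of $\Phi$, put
\[
h(x):=\log x+\frac{1-x^2}{1-x+x^2}\log2 .
\]
Then $h(\frac12)=h(1)=0$. With $y=x+1/x$,
\[
x(y-1)^2h'(x)=(y-1)^2+(y-4)\log2 .
\]
The right side increases with $y\ge2$. It is negative at $y=2$, where $x=1$, and positive at $y=\frac52$, where $x=\frac12$. So $h'$ changes sign exactly once in $(0,1)$, from positive to negative, at a point of $(\frac12,1)$. Hence $h<0$ on $(0,\frac12)$ and $h>0$ on $(\frac12,1)$, and both zeros of $h$ are simple.

It follows that $\Phi$ is continuous and positive on $(0,1]$. Finally, $\Phi\sim\frac32|\log x|$ as $x\to0$.
\end{proof}

The three weights of Lemma \ref{LD} are therefore positive:
\begin{equation}\label{K0}
K^+[\eta^0]\ge\frac\Phi x,\qquad K^-[\eta^0]=\frac{1-(1-x)^{3/2}}x\,\Phi\ge\Phi,\qquad K^0[\eta^0]=\sqrt x\,\Phi .
\end{equation}
Define
\[
\mathcal R(\Psi):=\frac1{2\pi^2}\int_0^1\eta^0\cdot\mathrm DF\,dx .
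\]
By Lemma \ref{LD} and \eqref{K0}, $\mathcal R(\Psi)\ge0$, with equality only if $\mathcal P=\mathcal M=\mathcal Q=0$. By \eqref{excess} and Proposition \ref{Psum},
\[
E_{1/\sqrt2}(\Psi)=\vartheta_3(i)^2\Big(\frac32+\mathcal R(\Psi)\Big).
\]

\begin{remark}
The factorization has a geometric explanation. The vector $(1,(1-x)^2,x^2)$ selects the combination $\frac12(\vartheta_3^6\Theta_1+\vartheta_4^6\Theta_2+\vartheta_2^6\Theta_3)$. This is the theta function of the measure on $\R^8$ obtained by gluing $P$, $M$, $Q$ to cosets of the lattice $D_6$. For $\Psi_\square$ it is the theta function of $E_8$. The special coupling is $2\vartheta_4(i)^6/\vartheta_3(i)^6=1/\sqrt2$, and at this one value the lower bound can also be deduced from the $E_8$ functions of \cite{CKMRV}.
\end{remark}

\section{The analysis near $\alpha=1/\sqrt2$}

Our aim here is the following estimate.

\begin{proposition}\label{Pnear}
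There is $\varepsilon_0>0$, independent of $\Psi$ and $\Gamma$, such that
\[
E_\alpha(\Psi)-E_\alpha^\square\ge\tfrac12\vartheta_3(i)^2\,\mathcal R(\Psi)\qquad\text{whenever}\qquad\Big|\frac\alpha{\sqrt2}-\frac12\Big|\le\varepsilon_0 .
\]
\end{proposition}

A direct perturbation fails. For $\alpha\ne1/\sqrt2$, the kernel of \eqref{excess} has $\eta_2(1)\ne0$, so one of $K^\pm$ tends to $-\infty$ as $x\to1$. We first show that this is the only obstruction.

\begin{lemma}\label{Ldom}
Let $\eta$ be a real-valued finite sum of kernels \eqref{kernel} with $\eta_2(1)=0$. Then there is $C$ such that $|K[\eta]|\le C\,K[\eta^0]$ on $(0,1)$ for each $K\in\{K^+,K^-,K^0\}$.
\end{lemma}

\begin{proof}
On $[\frac12,1)$ the three weights of $\eta$ are bounded, since $\eta_2=O(1-x)$. Near $0$, Lemma \ref{Lend} gives $K^+[\eta]=O(|\log x|/x)$ and $K^0[\eta]=O(\sqrt x\,|\log x|)$. It also gives
\[
K^-[\eta]=\eta_1-\eta_2+O(x|\eta_2|)=O(|\log x|).
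\]
Compare these bounds with \eqref{K0} and Proposition \ref{Ppos}.
\end{proof}

We remove the obstruction by using the fact that an odd sum of two squares is congruent to $1$ modulo $4$. Call a function $m$ on $\R$ \emph{admissible} if
\begin{itemize}
\item $m(s)=\sum_n\gamma_ne^{i\pi\tau_ns}$ is a finite sum with distinct $\tau_n\in\mathcal D$;
\item $m\ge0$, and $m$ vanishes on $1+4\Z$.
\end{itemize}
We have $\frac12(\Theta_1-\Theta_2)=\sum_kM(k)e^{i\pi\tau|k|^2}$, while $\frac12(\vartheta_3^2-\vartheta_4^2)$ is the sum of $e^{i\pi\tau|k|^2}$ over those $k\in\Z^2$ with $|k|^2$ odd. Hence, for admissible $m$,
\begin{equation}\label{pen}
0\le\sum_kM(k)\,m(|k|^2)=\sum_nv_n\cdot F(\lambda(\tau_n)),\qquad v_n:=\frac{\gamma_n}2\big(\vartheta_3^2,-\vartheta_4^2,0\big)(\tau_n).
\end{equation}
Let $\eta^m:=\sum_n\eta^{v_n,\lambda(\tau_n)}$ be the kernel of the right side. Since $m$ is real, its terms are symmetric under $(\gamma,\tau)\mapsto(\bar\gamma,-\bar\tau)$. So $\eta^m$ is real on $(0,1]$.

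\begin{lemma}\label{Lm}
There are admissible functions $m_+$ and $m_-$ with $\eta_2^{m_\pm}(1)=\pm4\log2$.
\end{lemma}

\begin{proof}
By \eqref{defect}, $\eta^m_2(1)=\sum_n\gamma_nG(\tau_n)$, where
\[
G:=\big(\lambda\log\lambda+(1-\lambda)\log(1-\lambda)\big)\Big(\vartheta_3^2+\frac{\vartheta_3^4}{\vartheta_4^2}\Big).
\]
From $\lambda=16q-128q^2+O(q^3)$ we get $\log\lambda=i\pi\tau+\log16-8q+O(q^2)$. So the first factor of $G$ is
\[
(i\pi\tau+\log16)\lambda-16q+128q^2+O(q^3),
\]
and the second is $2+16q+O(q^2)$. The remainders are real power series in $q$. Moreover
\[
\lambda\Big(\vartheta_3^2+\frac{\vartheta_3^4}{\vartheta_4^2}\Big)=\vartheta_2^4\big(\vartheta_3^{-2}+\vartheta_4^{-2}\big)=32q+512q^3+O(q^5).
\]
Therefore, for small $q$,
\[
G(\tau)=\sum_{j\ge1}(A_j+i\pi\tau B_j)q^j,\qquad A_j,B_j\in\R,\quad A_2=B_2=0,\quad B_3=512 .
\]
If all $\Im\tau_n$ are large, it follows that
\begin{equation}\label{jets}
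\eta_2^m(1)=\sum_{j\ge1}\big(A_jm(j)+B_jm'(j)\big).
\end{equation}

For large $t$ and $\kappa\in\{0,t\}$, take
\[
m(s)=\Big(1-\sin\frac{\pi s}2\Big)\,e^{-\pi t(s-3)}\,\Big(1+\kappa\big(1-e^{-\pi(s-3)}\big)\Big)^2 .
\]
This function is admissible, with $\tau_n\in\{0,\pm\frac12\}+i\{t,t+1,t+2\}$. It satisfies
\[
m(1)=m'(1)=0,\qquad m(3)=2,\qquad m'(3)=2\pi(2\kappa-t).
\]
For $j\ge4$ we have $|m(j)|+|m'(j)|\le Ct^3e^{-\pi t(j-3)}$. So \eqref{jets} gives
\[
\eta_2^m(1)=1024\pi(2\kappa-t)+O(1)\qquad(t\to\infty).
\]
For large $t$ this is positive when $\kappa=t$ and negative when $\kappa=0$. Multiplying by positive constants gives $m_+$ and $m_-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pnear}]
Write $\alpha/\sqrt2=\frac12\pm\varepsilon$ with $\varepsilon\ge0$. Let $\eta^1$ be the kernel for $w=\frac12$ and $v=(0,1,0)$. By \eqref{defect}, $\eta_2^1(1)=4\log2$. So the two kernels
\[
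\eta^\pm:=\pm\eta^1-\eta^{m_\pm}
\]
satisfy the hypothesis of Lemma \ref{Ldom}. Let $C$ be a constant valid for both, and put $\varepsilon_0=1/(2C)$.

By \eqref{excess}, \eqref{pen} and Proposition \ref{Psum},
\[
\frac{E_\alpha(\Psi)-E^\square_\alpha}{\vartheta_3(i)^2}=\varepsilon\sum_kM(k)\,m_\pm(|k|^2)+\frac1{2\pi^2}\int_0^1(\eta^0+\varepsilon\eta^\pm)\cdot\mathrm DF\,dx .
\]
The first term is nonnegative. For $\varepsilon\le\varepsilon_0$, Lemmas \ref{LD} and \ref{Ldom} show that the second is at least $\frac12\mathcal R(\Psi)$.
\end{proof}

\section{Proof of Theorem \ref{Th1} and its corollaries}

It remains to identify the minimizers. For this we use Proposition \ref{Pex} with $k\neq0$. A rigidity result in the hexagonal setting, also based on integer shells, appears in \cite{AR}.

\begin{lemma}[Rigidity]\label{Lrig}
Let $0\ne\psi\in\LL$ have periodic modulus. Suppose that every Fourier frequency $k$ of $|\psi|^2$ satisfies $|k|^2\in\Z$. Then $\psi$ is a multiple of $T_{z_0}\psi_L$ for some $z_0$ and some square lattice $L$ of covolume one.
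\end{lemma}

\begin{proof}
Take $\psi_1=\psi$, and let $\Sigma$ be the support of $W_{11}$. Let $a,b\in\Sigma$, and put $k=a+b$ and $\mu=\mu^k_{11,11}$.

Every atom $\xi$ of $\mu$ has $|\frac k2\pm\xi|^2\in\Z$, hence $2\xi\cdot k\in\Z$. So $\mu$ is unchanged by multiplication by $e^{4\pi i\xi\cdot k}$. By Proposition \ref{Pex}, $\mu$ is then invariant under translation by $2ik$. Since $\frac{a-b}2$ is an atom of $\mu$, we get $a\pm2ik\in\Sigma$.

Expanding $|a\pm2ik|^2$ gives $4|k|^2\pm4\Im(a\bar b)\in\Z$. Thus $8|k|^2$ and $8\Im(a\bar b)$ are integers, and so is $16\Re(a\bar b)=8(|k|^2-|a|^2-|b|^2)$. So $16a\bar b$ is a Gaussian integer, and its norm $256|a|^2|b|^2$ is divisible by $256$. Since $1+i$ is the only Gaussian prime above $2$, it follows that
\[
a\bar b\in\Z[i]\qquad\text{for all }a,b\in\Sigma .
\]

By Lemma \ref{Lzero}, $\psi$ has zeros, so $\Sigma$ contains some $b\ne0$. The $\Z[i]$-module generated by $\Sigma$ lies in $\bar b^{-1}\Z[i]$, so it equals $\omega\Z[i]$ for some $\omega\neq0$. The number $|\omega|^2$ is a $\Z[i]$-combination of products $a\bar b$ with $a,b\in\Sigma$, so it is a positive integer.

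Now $|\psi|$ is periodic under the square lattice $L$ dual to $\omega\Z[i]$, whose cell has area $|\omega|^{-2}$. By Lemma \ref{Lzero} this area is an integer. Hence $|\omega|=1$, and $\psi$ has exactly one zero $z_0$ modulo $L$. The quotient $\psi/T_{z_0}\psi_L$ is entire with periodic modulus, so it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Put $\alpha_\pm=\sqrt2(\frac12\pm\varepsilon_0)$. The inequality follows from Proposition \ref{Pnear}, and $\Psi_\square$ attains it.

Suppose that equality holds. Then $\mathcal R(\Psi)=0$, so $\mathcal P=\mathcal M=0$. Thus $P$ is supported where $|k|^2$ is an even integer, and $M$ where $|k|^2$ is an odd integer. In particular $M(0)=0$, so both components have mean square one. Both satisfy the hypothesis of Lemma \ref{Lrig}, because $|W_{jj}|^2\le2(P+M)$.

After a rotation and a magnetic translation, $\psi_1=\psi_{\Z^2}$ up to a phase. For $k=1$ and $k=i$ we have $P(k)=0$, so $W_{22}(k)=-W_{11}(k)\ne0$ by \eqref{psiL}. Hence the square lattice of $\psi_2$ is $\Z^2$ as well. Its shift $z_0$ satisfies $e^{2\pi ik\cdot z_0}=-1$ for $k=1,i$, so $z_0\equiv\frac{1+i}2$ modulo $\Z^2$.
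\end{proof}

\begin{proof}[Proof of Corollary \ref{Co1}]
Let $\Pi$ be the integral operator with kernel $e^{\pi z\bar\zeta-\pi|z|^2/2-\pi|\zeta|^2/2}$, whose modulus is $e^{-\pi|z-\zeta|^2/2}$. It maps $L^\infty$ into $\LL$, is the identity on $\LL$, and commutes with every $T_a$.

The integrands are bounded, so it suffices to let $R$ run through even integers. Then $\gamma\mapsto T_\gamma$ is a representation of $R\Z^2$, and
\[
\psi_j^R:=\Pi\sum_{\gamma\in R\Z^2}T_\gamma(\mathbf 1_{B_R}\psi_j),\qquad j=1,2,
\]
form a periodic pair, bounded uniformly in $R$. For $z\in B_R$,
\[
|\psi_j^R(z)-\psi_j(z)|\le2\|\psi_j\|_\infty\int_{\C\setminus B_R}e^{-\pi|z-\zeta|^2/2}\,d\zeta .
\]
The integral of the right side over $B_R$ is $O(R)$. So replacing $\psi_j$ by $\psi_j^R$ changes the mean mass and the mean energy on $B_R$ by $O(1/R)$. Normalize $(\psi_1^R,\psi_2^R)$, apply Theorem \ref{Th1}, and let $R\to\infty$.
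\end{proof}

\begin{proof}[Proof of Corollary \ref{Co2}]
The middle column is Theorem \ref{Th1}. For the other two, Poisson summation over $\Lambda$ in Theorem A gives
\[
1-f_y(0)+\widehat f_y(0)=\theta_\triangle(y).
\]
Put $N=P+M$, so that $N(0)\ge1$.

Let $-1<\alpha\le0$. By \eqref{Pars},
\[
E_\alpha=\sum\big((1+\alpha)N-2\alpha M\big)e^{-\pi|k|^2}\ge(1+\alpha)\sum Ne^{-\pi|k|^2}.
\]
By \eqref{dual},
\[
\sum Ne^{-\pi|k|^2}\ge N(0)\big(1-f_1(0)\big)+\sum N\widehat f_1\ge N(0)\,\theta_\triangle(1)\ge\theta_\triangle(1).
\]
The pair $(\psi_\Lambda,\psi_\Lambda)$ attains the bound.

Let $\alpha=1$ and $\varphi(k)=f_2(k/\sqrt2)$. Then $\varphi\le e^{-\pi|k|^2}$, $\widehat\varphi\ge0$ and $\widehat\varphi(0)=2\widehat f_2(0)$. By \eqref{dual},
\[
\tfrac12E_1=\sum Pe^{-\pi|k|^2}\ge1-\varphi(0)+\tfrac12\sum(N+Q)\widehat\varphi\ge1-f_2(0)+\widehat f_2(0)=\theta_\triangle(2).
\]
Let $L$ be rectangular with side ratio $\sqrt3$, and let $z_0$ be the centre of a cell. Then $\{k\in L^*:k\cdot z_0\in\Z\}$ is a hexagonal lattice of covolume two, so \eqref{ansatz} equals $2\theta_\triangle(2)$.
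\end{proof}

\end{document}
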